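# Proof of saturated itinerant ferromagnetism in repulsive Fermi mixtures of arbitrary mass ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional mixture of two Fermi gases with mass ratio $r\ge1$ and a repulsive interspecies potential of scattering length $a$. We prove that above a critical coupling the ground state splits into fully polarized domains, and that its energy density is exactly that of two ideal gases. For hard spheres and every mass ratio, equal masses included, the critical value of $k_\downarrow a$ lies between two constant multiples of $r^{-2/5}$, where $k_\downarrow$ is the Fermi momentum of the heavy domain. For $r\to\infty$ the threshold is $k_\downarrow a=(3\pi/2)\lambda_*r^{-2/5}$, independently of the shape of the short-range potential. The number $\lambda_*$ is fixed by a one-body problem, and we show that $1\le\lambda_*\le5$. The repulsive-polaron criterion corresponds to $\lambda_*=1$, which we show to be a consequence of the Lieb–Thirring conjecture.

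## 1 Introduction

Atomic Fermi mixtures allow one to vary the interaction strength, the populations and the masses of a many-body system [1]. They are therefore a natural setting for Stoner's proposal that repulsion alone can polarize a Fermi gas [2]. Since the two populations are conserved, itinerant ferromagnetism (IFM) appears as a separation into polarized domains, which several experiments have looked for [3].

The fully separated state is usually tested by moving one atom across a domain wall, where it becomes a repulsive polaron [4]. Massignan and Bruun applied this test at general mass ratio within the ladder approximation, and found that mass imbalance lowers the critical coupling [5]. The phase diagram has also been studied by Monte Carlo, mean-field and second-order methods [6–10]. In particular, Cui and Ho showed that the separated state lies below the homogeneous mixture at large mass ratio [8]. These comparisons involve selected competitors. They do not exclude clusters of minority atoms, modulated phases or other correlated states.

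Rigorous proofs of segregation exist on the lattice, for the Falicov–Kimball and strongly asymmetric Hubbard models [11,12]. There the heavy domain is a filled band without density fluctuations, and the case of two metallic domains was left open in Ref. [12]. We know of no earlier proof for a three-dimensional continuum gas.

In this paper we prove stability against all many-body states. We first obtain a necessary condition from a dilute gas of polarons. We then analyze light fermions in a classical heavy medium, and show that this problem bounds the energy of the mixture once the domains are known. Next we locate the domain walls by a procedure that costs nothing in either pure phase. Combining these steps gives the optimal dependence of the critical coupling on the mass ratio and its sharp asymptotic form.

## 2 Formalism

We consider light $\uparrow$ fermions at $X=(x_i)$ and heavy $\downarrow$ fermions at $Y=(y_j)$ in a cube $\Lambda$ with hard walls. With $\hbar=1$ and $r=m_\downarrow/m_\uparrow\ge1$,

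$$H=-\sum_i\frac{\nabla_{x_i}^2}{2m_\uparrow}-\sum_j\frac{\nabla_{y_j}^2}{2m_\downarrow}+\sum_{i,j}v(x_i-y_j).\tag{1}$$

The potential $v\ge0$ is radial and has range $R_0$. For hard spheres, $v=\infty$ when $|x|<a=R_0$.

In the fully separated state, equal pressures require $k_\downarrow=r^{1/5}k_\uparrow$ [5]. For mean densities $\bar n_\uparrow,\bar n_\downarrow>0$, the heavy Fermi momentum and the energy density are

$$k_\downarrow^3=6\pi^2(\bar n_\downarrow+r^{3/5}\bar n_\uparrow),\qquad \varepsilon_{\rm sep}=\frac{k_\downarrow^5}{20\pi^2m_\downarrow}.\tag{2}$$

We call the mixture *saturated* if its ground-state energy density equals $\varepsilon_{\rm sep}$ in the thermodynamic limit. For hard spheres this property is monotone in $a$, and so defines a threshold $a_c$. The relevant coupling is

$$\lambda=\frac{2}{3\pi}\,r^{2/5}k_\downarrow a .\tag{3}$$

We shall prove three statements.

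**Any mass ratio:** There is an absolute constant $C_0$ such that, for hard spheres and all $r\ge1$,

$$\tfrac34\,r^{-2/5}\le k_\downarrow a_c\le C_0\,r^{-2/5}.\tag{4}$$

**Large mass ratio:** Let $\lambda_*\in[1,5]$ be the number defined in Sec. 4. For each positive $\lambda\ne\lambda_*$ there is an $\eta>0$ with the following property. If $r\ge1/\eta$ and $k_\downarrow R_0\le\eta$, a mixture with coupling $\lambda$ is saturated when $\lambda>\lambda_*$ and is not saturated when $\lambda<\lambda_*$. In particular, for hard spheres,

$$\lim_{r\to\infty}r^{2/5}k_\downarrow a_c=\frac{3\pi}{2}\lambda_*.\tag{5}$$

**Domains:** Let $\mathcal V_d$ be the volume of the points of $\Lambda$ that lie within a fixed distance $d$ of both species. For hard spheres with $k_\downarrow a\ge C_0r^{-2/5}$, and in the case $\lambda>\lambda_*$ above, every ground state has

$$\langle\mathcal V_d\rangle=O(|\Lambda|^{2/3}).\tag{6}$$

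From now on $2m_\uparrow=k_\uparrow=1$. Then $\epsilon_{F\uparrow}=1$, $\epsilon_{F\downarrow}=k_\downarrow^{-3}$, and the pressure is $P=1/15\pi^2$. Also $\lambda=4\pi an_\downarrow$ with $n_\downarrow=k_\downarrow^3/6\pi^2$. The symbols $c,C$ denote positive absolute constants, and subscripts indicate any other dependence.

We work with $\Omega=H-N_\uparrow-\epsilon_{F\downarrow}N_\downarrow$. Two ideal gases in compartments a distance $R_0$ apart give

$$\langle\Omega\rangle\le-P|\Lambda|+O(|\Lambda|^{2/3}),\tag{7}$$

so a matching lower bound proves saturation.

Conversely, suppose that a cube of side $l$ admits a state with

$$\langle\Omega\rangle<-P(l+R_0)^3.\tag{8}$$

Since $\Omega$ conserves particle numbers, we may take them to be definite. Fill a small fraction of $\Lambda$ with non-interacting copies of this state, and the rest with the separated state. The gain is linear in that fraction. Readjusting the densities costs only at second order, because the gradient of $\varepsilon_{\rm sep}$ is $(\epsilon_{F\uparrow},\epsilon_{F\downarrow})$. Hence Eq. (8) excludes saturation.

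## 3 Energy of the repulsive polarons

Let $f$ solve $-(1+1/r)\nabla^2f+vf=0$ for $|x|<R$, with $R>R_0$ and $f=1$ outside. Both $f$ and $|x|^2f'$ are nondecreasing, and $f\ge1-a/|x|$ [13]. With $e_f=(1+1/r)|\nabla f|^2+vf^2$, one has

$$\int e_f=\frac{4\pi a(1+1/r)}{1-a/R},\quad\int(1-f^2)\le4\pi aR^2,\quad\int|\nabla f|\le\frac{4\pi aR}{1-a/R}.\tag{9}$$

Following Dyson [14], we dress a light atom with $F(x,Y)=\min_jf(x-y_j)$. Writing $V_Y(x)=\sum_jv(x-y_j)$, we have

$$|\nabla_xF|^2+\frac{|\nabla_YF|^2}{r}+V_YF^2\le\sum_je_f(x-y_j),\qquad1-F^2\le\sum_j[1-f^2(x-y_j)].\tag{10}$$

Fill $\Lambda$ with a heavy Fermi sea $\Phi(Y)$, and divide it into subcubes with Dirichlet ground states $\varphi_n$ of energy $e_0<1$. For $0<\zeta<1$, consider

$$\Phi(Y)\bigotimes_n\Big[\sqrt{1-\zeta Z_n}\,|0\rangle+\sqrt\zeta\,|\varphi_nF\rangle\Big],\qquad Z_n(Y)=\int\varphi_n^2F^2dx\le1,$$

where each subcube holds zero or one light atom.

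Every bracket is real and normalized for all $Y$, so the heavy kinetic energy has no cross terms. By the Schwarz inequality, the squared $Y$-gradient of a bracket is at most $\frac{\zeta}{1-\zeta}\int\varphi_n^2|\nabla_YF|^2$. Also $\int|\nabla_x(\varphi_nF)|^2=e_0Z_n+\int\varphi_n^2|\nabla_xF|^2$. In the thermodynamic limit, the mean change of $\langle\Omega\rangle$ per subcube is therefore at most

$$\zeta\left[\frac{\lambda(1+1/r)}{(1-\zeta)(1-a/R)}-(1-e_0)(1-\lambda R^2)\right].$$

Taking $\zeta$ and $e_0$ small, we find that Eq. (8) holds whenever

$$\frac{\lambda(1+1/r)}{1-a/R}+\lambda R^2<1.\tag{11}$$

For hard spheres with $r^{2/5}k_\downarrow a\le3/4$, we have $\lambda\le1/2\pi$ and $a\le3/4$. With $R=2a$, the left side is at most $25/8\pi<1$. This proves the lower bound in Eq. (4).

## 4 Light fermions in a heavy medium

Let $0\le\gamma\le1$ be a one-body density matrix on $\mathbb R^3$, with density $\rho$, finite trace and finite kinetic energy. Let $0\le u(x)\le1$ be a heavy density in units of $n_\downarrow$, equal to 1 outside a bounded set. With $h=p^2-1$, define

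$$\mathcal E_\lambda[\gamma,u]={\rm Tr}\,h\gamma+\int[\lambda u\rho+W(u)],\qquad W(u)=P\big(1-\tfrac52u+\tfrac32u^{5/3}\big).\tag{12}$$

We define $\lambda_*$ as the smallest $\lambda$ for which $\mathcal E_\lambda\ge0$ for all such $\gamma$ and $u$. A single broad orbital with $u=1$ shows that $\lambda_*\ge1$.

Since $u^{-1/3}\ge(4-u)/3$, we have

$$W(u)\ge P(1-u)^2(1-u/2)\ge P(1-u)^{5/2}.\tag{13}$$

The Lieb–Thirring conjecture [15] states that ${\rm Tr}\,p^2\gamma\ge\frac35(6\pi^2)^{2/3}\int\rho^{5/3}$ (see Ref. [16] for recent progress). Assuming it and minimizing over $\rho$ gives $\mathcal E_1\ge\int[W-P(1-u)^{5/2}]\ge0$, so that $\lambda_*=1$. We make no further use of the conjecture.

**Upper bound on $\lambda_*$:** Let $0\le s(x)\le1$, and let $\sigma=1-s$ have bounded support. Write $h=h_+-h_-$ with $h_\pm\ge0$ the positive and negative parts. From ${\rm Tr}\,\sigma h_-\sigma=P\int\sigma^2$ we obtain

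$${\rm Tr}\,h\gamma=E_{\rm ph}-P\int\sigma^2-{\rm Tr}\,sh_-s\gamma-2{\rm Re}\,{\rm Tr}\,sh_-\sigma\gamma,\tag{14}$$

where $E_{\rm ph}={\rm Tr}\,h_+\gamma+{\rm Tr}\,\sigma h_-\sigma(1-\gamma)$ is a particle-hole energy. If $\gamma$ is supported in a bounded set $D$, the choice $\sigma=1_D$ gives the Berezin–Li–Yau bound [17],

$${\rm Tr}\,h\gamma\ge-P|D|+{\rm Tr}\,h_+\gamma.\tag{15}$$

For general $\gamma$ we extract a surface energy from $E_{\rm ph}$, in the spirit of Refs. [11,18]. In Hilbert–Schmidt norms,

$$E_{\rm ph}\ge\|h_+^{1/2}\gamma\sigma\|_2^2+\|(1-\gamma)\sigma h_-^{1/2}\|_2^2 .$$

The momentum kernels of $\gamma\sigma$ and $(1-\gamma)\sigma$ add up to $\hat\sigma(p'-p)$. Minimizing over the splitting gives

$$E_{\rm ph}\ge\int\frac{d^3q}{(2\pi)^6}|\hat\sigma(q)|^2w_1(q),\qquad w_1=\int_{|p|<1<|p+q|}\frac{h_-(p)\,h_+(p+q)}{h_-(p)+h_+(p+q)}\,d^3p.\tag{16}$$

The last two terms of Eq. (14) obey

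$${\rm Tr}\,sh_-s\gamma\le\int s\rho,\qquad2|{\rm Tr}\,sh_-\sigma\gamma|\le\tfrac52\int s\rho+\tfrac25\|\sqrt s\,h_-\sigma\|_2^2 .$$

To bound this norm we use the following identity, valid for any even integrable kernel $k$:

$$\iint k(x-x')s(x)\sigma(x')=\int k\int s\sigma+\tfrac12\iint k(x-x')[\sigma(x)-\sigma(x')]^2.\tag{17}$$

Take for $k$ the squared position kernel of $h_-$. Then $\int k=4P/7$, and the last term is $\frac12\|[\sigma,h_-]\|_2^2$. Since $\sigma^2\le\sigma$,

$$\|\sqrt s\,h_-\sigma\|_2^2\le\frac{4P}7\int s\sigma+\int\frac{d^3q}{(2\pi)^6}|\hat\sigma|^2w_2,\qquad w_2=\tfrac12\int[h_-(p+q)-h_-(p)]^2d^3p.$$

To compare the weights, set $t=|q|/2$ and let $z$ be the component of $p+q/2$ along $q$. Put $e=1-p^2$, $\Delta=4tz$ and $E=[1-(z-t)^2]_+$. For $t\le1$, splitting the integrals at $z=1-t$ gives

$$w_1=\pi\int_0^\infty dz\int_0^{\min(\Delta,E)}e\Big(1-\frac e\Delta\Big)de\ \ge\ \frac\pi6\int_0^\infty\min(\Delta,E)^2dz=\frac{8\pi}9t^2\Big(1-t+\frac{t^3}5\Big),$$

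$$w_2=\pi\int_0^\infty dz\int_0^E\min(e,\Delta)^2de=\frac{32\pi}{15}t^2\Big(1-\frac{5t}4+\frac{t^3}2-\frac{3t^5}{28}\Big).$$

For $t>1$ the final expressions are replaced by their values at $t=1$. Because $\frac14-\frac3{10}t^2+\frac3{28}t^4>0$, we have $w_2\le\frac{12}5w_1$. Collecting terms,

$${\rm Tr}\,h\gamma\ge\tfrac1{25}E_{\rm ph}-P\int\big(\sigma^2+\tfrac8{35}s\sigma\big)-\tfrac72\int s\rho.\tag{18}$$

From now on we set $s=\min(1,10u/7)$. For $u=0.7s$, Eq. (13) gives $W/P\ge1-1.75s+0.98s^2-0.1715s^3\ge(1-s)(1-3s/4)$. Thus, for all $u$,

$$W(u)\ge P\sigma(\sigma+s/4).\tag{19}$$

Equations (18) and (19) yield $\mathcal E_5\ge\frac1{25}E_{\rm ph}+\frac{3P}{140}\int s\sigma\ge0$. Hence $\lambda_*\le5$.

**Cost of mixing:** Define

$$\mathcal S=\iint_{|x-x'|\le1}s(x)\sigma(x'),\qquad\mathcal R[\gamma,u]=\mathcal S+{\rm Tr}\,h_+\gamma+\int s\rho .$$

Since $w_1\ge c\min(q^2,1)$, Eqs. (16) and (17) give $\mathcal S\le C(E_{\rm ph}+\int s\sigma)$. Together with $u\ge0.7s$, this shows that $\mathcal E_6\ge c\mathcal R$. The functional is affine and nondecreasing in $\lambda$, and $\mathcal E_{\lambda_*}\ge0$. Therefore

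$$\mathcal E_\lambda\ge c_\lambda\mathcal R\qquad\text{for every }\lambda>\lambda_*.\tag{20}$$

We also need a consequence of the Pauli principle. Split each orbital at $|p|=2$. The slow parts have bounded density, and the fast parts have total weight at most $\frac13{\rm Tr}\,h_+\gamma$. Hence, for any function $0\le\phi\le1$,

$$\int\phi\rho\le C\int\phi+{\rm Tr}\,h_+\gamma.\tag{21}$$

## 5 Energy of the mixture for given domains

We divide $\Lambda$ into *boxes* $b$ of side $L\ge1$, and each box into *cells* $Q$ of side $\ell=K/k_\downarrow$. Enlarging $\Lambda$ to fit the boxes only affects surface terms. We choose $K$ so that $\bar N=K^3/6\pi^2$ is a positive integer. Let $|b-b'|$ be the sup-norm distance between box centres in units of $L$, and write $b\sim b'$ if it equals 1.

In this section we fix a union $A$ of boxes, and assume that no light atom lies in or next to a box of $A$. Let $B=\Lambda\setminus A$. On a cell of $B$ with $N_Q$ heavy atoms we set $u=\min(1,N_Q/\bar N)$, and outside $B$ we set $u=1$.

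A cell is *regular* if the balls of radius $\delta\ell$ around its heavy atoms are disjoint and contained in the cell. Let $I$ be the union of the irregular cells of $B$, and $A'$ the union of the cells of $A$ that touch $B$.

**Heavy atoms:** For any $J\ge0$ and $\delta\le\delta_0(K,J)$, the heavy kinetic energy satisfies

$$T_\downarrow-\epsilon_{F\downarrow}N_\downarrow\ge-P|\Lambda|+\int W(u)+J|I|-\frac CK\int_Bu-C|A'|.\tag{22}$$

To show this, we impose Neumann conditions on the cells of $B$, which lowers the energy. We temporarily use units with $k_\downarrow=\epsilon_{F\downarrow}=1$. Energy densities are unchanged, and cells have side $K$.

Comparing the sum over the levels of a cell with an integral, and counting separately the levels with a vanishing quantum number, gives

$$\sum_{n\in\mathbb N_0^3}\big(\mu-\pi^2n^2/K^2\big)_+\le PK^3\mu^{5/2}+C\mu(1+K^2\mu).\tag{23}$$

For $N_Q\ge1$, take $\mu=u^{2/3}$ and use $u\ge K^{-3}$. This gives

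$$T_Q-N_Q\ge K^3[W(u)-P-Cu/K],$$

and empty cells give equality.

We can add $JK^3$ to the right side on irregular configurations. For large $N_Q$ the kinetic energy alone suffices. For each of the finitely many remaining $N_Q\ge1$, increasing $C$ makes the inequality strict, so the difference of its two sides is at least $c_{K,N_Q}(T_Q+1)$. The irregular subset of $Q^{N_Q}$ has vanishing measure as $\delta\to0$. By the Hölder and Sobolev inequalities, its indicator is at most $o(1)(T_Q+1)$ as a quadratic form.

In $A$ we use the IMS localization formula [19] with the functions $\cos\theta$ and $\sin\theta$. Here $\theta=\frac\pi2[1-{\rm dist}_\infty(y,B)/K]_+$, so that $|\nabla\theta|^2\le1_{A'}$ on $A$. Including this error, the cosine part contributes at least $-P|A|-C|A'|$, by Eqs. (15) and (21). The sine part lives on $A'$ and contributes at least $-C|A'|$, by Eq. (23) with $\mu=2$. This proves Eq. (22).

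**Light atoms:** Fix $Y$, and let $\gamma$ be the conditional density matrix of the light atoms. Let $s_b$ be the mean of $s$ on $b$. Set $\chi_b=1$ if $b$ contains a light atom, and $\chi_b=0$ otherwise. We measure the amount of interface by a sum over ordered pairs,

$$G=\sum_{b\sim b'}s_b\,(1-s_{b'}+\chi_{b'}).$$

We now prove, in two regimes, a bound of the form

$${\rm Tr}(h+V_Y)\gamma+\int W(u)\ge g\langle G\rangle-J|I|-\xi\int_Bu.\tag{24}$$

**Wide cores:** Take hard spheres with $a\ge4L$. No light atom can lie in or next to a box with $s_b>0$, so $s_b\chi_{b'}=0$. Let $D$ be the union of the remaining boxes, on which $W=P$. By Eqs. (15) and (19), the left side of Eq. (24) is at least $\frac P4\int_{\Lambda\setminus D}\sigma\ge cL^3G$. Thus Eq. (24) holds with

$$g=cL^3,\qquad J=\xi=0.\tag{25}$$

**Short-range potentials:** Let $\lambda>\lambda_*$ and $2R_0\le\delta\ell$. Choose $0<\kappa\le1$ with $\lambda'=\lambda/(1+\kappa)^6>\lambda_*$. In each regular cell of $B$, select $\bar Nu$ heavy atoms. Around each of them, at $y$, consider the ball of radius $\delta\ell$ and the shell $\Sigma$ between radii $\delta\ell/2$ and $\delta\ell$. Dyson's lemma [13,14] states that, for any $\psi$,

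$$\int_{\rm ball}\big[|\nabla\psi|^2+v(x-y)|\psi|^2\big]\ge\frac{4\pi a}{|\Sigma|}\int_\Sigma|\psi|^2.$$

We have used that a static scatterer has a scattering length of at least $a$. The Poincaré inequality on the cell gives

$$\frac1{\ell^3}\int_Q|\psi|^2\le\frac{1+\kappa}{|\Sigma|}\int_\Sigma|\psi|^2+\frac{C_{\kappa,\delta}}{\ell}\int_Q|\nabla\psi|^2.$$

We sum over orbitals and selected atoms, using $4\pi a\bar N=\lambda\ell^3$. With $\tau$ the kinetic energy density and $U$ the union of the balls,

$$\lambda\int_{B\setminus I}u\rho\le(1+\kappa)\Big[\int_U\tau+{\rm Tr}\,V_Y\gamma\Big]+C_{\lambda,\delta}\ell^2\int_Bu\tau,\qquad|U|\le CK^3\delta^3\int_Bu.$$

As in Ref. [20], only fast momenta should pay for the scattering. We split the orbitals at $|p|=p_0$, label the parts by $<$ and $>$, and put $T_>=\int\tau_>$. The Pauli principle gives $\rho_<\le p_0^3$ and $\tau_<\le p_0^5$. Moreover,

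$$\tau\le(1+\kappa)\tau_>+\frac{2\tau_<}\kappa,\qquad\rho_<\le(1+\kappa)\rho+\frac{2\rho_>}\kappa,\qquad\int\rho_>\le\frac{T_>}{p_0^2}.$$

We use $\rho_<\le p_0^3$ on $I$, and recall that $\rho=0$ outside $B$. This yields

$$\lambda\int u\rho_<\le(1+\kappa)^3(T_>+{\rm Tr}\,V_Y\gamma)+\Big[\frac{2\lambda}{\kappa p_0^2}+C_{\lambda,\delta}\ell^2\Big]T_>+J|I|+\xi\int_Bu,$$

$$J=\lambda p_0^3,\qquad\xi=\frac{p_0^5}\kappa\big(CK^3\delta^3+C_{\lambda,\delta}\ell^2\big).\tag{26}$$

Fix $p_0$, depending only on $\lambda$, so that $2\lambda/\kappa p_0^2\le\kappa/2$ and $1-p_0^{-2}\ge1/(1+\kappa)$. For small $\ell$ the square bracket is at most $\kappa$, and hence

$$\lambda'\int u\rho_<\le\frac{T_>+{\rm Tr}\,V_Y\gamma}{(1+\kappa)^2}+J|I|+\xi\int_Bu.$$

Since ${\rm Tr}\,h\gamma\ge{\rm Tr}\,h\gamma_<+T_>/(1+\kappa)$, the left side of Eq. (24) is at least

$$\mathcal E_{\lambda'}[\gamma_<,u]+\tfrac\kappa4T_>-J|I|-\xi\int_Bu.$$

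We have $\mathcal R[\gamma,u]\le2\mathcal R[\gamma_<,u]+3T_>$. By Eq. (20), the first two terms are therefore at least $c_\lambda\mathcal R[\gamma,u]$.

It remains to compare $\mathcal R$ with $G$. The function $\omega(z)=\int s(x)\sigma(x+z)dx$ is subadditive, because $s(x)\sigma(x'')\le s(x)\sigma(x')+s(x')\sigma(x'')$. With $n=\lceil4L\rceil$ we get

$$L^6\sum_{b\sim b'}s_b(1-s_{b'})\le\int_{|z|\le n}\omega\le n^4\mathcal S.$$

Next, $\langle\chi_{b'}\rangle\le\int_{b'}(s+\sigma)\rho$. Applying Eq. (21) to $\phi=\frac1{26}\sum_{b\sim b'}s_b\,\sigma1_{b'}$, for which $\int\phi\le CL\mathcal S$, gives $\sum_{b\sim b'}s_b\langle\chi_{b'}\rangle\le CL\mathcal R$. Hence $\langle G\rangle\le CL\mathcal R$, and Eq. (24) holds with the parameters (26) and

$$g=c_\lambda/L.\tag{27}$$

## 6 Locating the domain walls

The errors above are proportional to $\int_Bu$, so the bulk of the heavy domain must be placed in $A$. We cannot define $A$ by measuring the heavy density, since this would cost an extensive energy even in a pure Fermi sea. Instead we perform a weak measurement of which species dominates near each box.

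Let $d_b$ be the sup-norm distance from the centre of $b$ to the nearest light atom, in units of $L$. Let $\nu_b$ be the mean of $\min(1,10N_Q/7\bar N)$ over the cells of $b$. Thus $s_b=\nu_b$ in $B$, while $s_b=1$ in $A$. Define

$$\alpha_b=e^{-d_b},\qquad\beta_b^0=\sum_{b'}e^{-|b-b'|}\nu_{b'},\qquad\beta_b(Y)=\sup_{Y'}e^{-2\|Y-Y'\|_\infty/\ell}\beta_b^0(Y').$$

These are positive, since both species are present.

The capped cell count is subadditive. Moving every heavy atom by at most $n$ cells therefore multiplies $\beta_b^0$ by at most $(2n+1)^3e^n$. It follows that $\beta_b^0\le\beta_b\le C\beta_b^0\le C$. We also have $|\nabla_X\log\alpha_b|\le1/L$ and $|\nabla_Y\log\beta_b|\le2/\ell$. Both weights change by bounded factors between neighbouring boxes.

Set

$$t_b=\frac{\beta_b}{\alpha_b+\beta_b},\qquad\vartheta_b=\frac\pi2\min\big(1,(d_b-2)_+\big),\qquad\mathcal M=\sum_bt_b(1-t_b).$$

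Each box independently receives one of three labels, with amplitudes

$$\sqrt{t_b}\sin\vartheta_b,\qquad\sqrt{t_b}\cos\vartheta_b,\qquad\sqrt{1-t_b}.$$

The first label puts the box in $A$, with probability $p_b=t_b\sin^2\vartheta_b$. The other two put it in $B$.

For each labelling, we multiply the wavefunction by the product of its amplitudes. This preserves antisymmetry. The resulting state satisfies the assumption of Sec. 5, because $p_b>0$ requires $d_b>2$. We denote by $\mathbb E$ the average over labels at fixed $X,Y$.

**Cost of the labels:** By the IMS formula, the energies of the labelled states add up to the original energy plus the expectation of

$$\mathcal L=\sum_b\Big[\frac{t_b(1-t_b)}4\Big(|\nabla_X\log\alpha_b|^2+\frac{|\nabla_Y\log\beta_b|^2}r\Big)+t_b|\nabla_X\vartheta_b|^2\Big].$$

If $d_b\le3$, then $1-t_b\ge c$. If $d_b>3$, then $\vartheta_b=\pi/2$. Since $r\ell^2\ge K^2$, we obtain

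$$\mathcal L\le C(L^{-2}+K^{-2})\mathcal M.\tag{28}$$

The same alternative gives $1-p_b\le C(1-t_b)$. We also have $p_b\le t_b$, $\nu_b\le\beta_b\le Ct_b$ and $u\le s$. Therefore

$$\mathbb E\int_Bu\le L^3\sum_b\nu_b(1-p_b)\le CL^3\mathcal M,\qquad\mathbb E|A'|\le C\ell L^2\sum_{b\sim b'}p_b(1-p_{b'})\le C\ell L^2\mathcal M.\tag{29}$$

**Gain from the interfaces:** We now show that, in every configuration,

$$\mathcal M\le C\,\mathbb EG.\tag{30}$$

By independence, $\mathbb EG=\sum_{b\sim b'}\bar s_b\bar\sigma_{b'}$, where $\bar s_b=p_b+(1-p_b)\nu_b$ and $\bar\sigma_b=1-\bar s_b+\chi_b$.

Consider first a nearly empty region, $\alpha_b+\beta_b\le e^{-3}$. Then $d_b\ge3$, so $\bar s_b\ge t_b$. Any neighbour has $\nu_{b'}\le e\beta_b<1/2$, so $\bar\sigma_{b'}\ge(1-t_{b'})/2\ge c(1-t_b)$. These boxes contribute at most $C\,\mathbb EG$ to $\mathcal M$.

For all other boxes,

$$t_b(1-t_b)\le e^6\alpha_b\beta_b\le C\sum_{b_1,b_2}e^{-|b-b_1|-|b-b_2|}\chi_{b_1}\nu_{b_2}.$$

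Let $n=\max(1,|b-b_1|,|b-b_2|)$, and let $G_{b,n}$ be the part of $\mathbb EG$ coming from pairs within distance $n$ of $b$. We claim that $\chi_{b_1}\nu_{b_2}\le4G_{b,n}$. We may assume $\chi_{b_1}=1$, so that $\bar\sigma_{b_1}\ge1$.

- If $\bar\sigma\ge1/2$ throughout this neighbourhood, then $b_2$ and one of its neighbours contribute at least $\nu_{b_2}/2$.
- Otherwise, by connectedness, a box with $\bar\sigma<1/2$, and hence $\bar s>1/2$, touches a box with $\bar\sigma\ge1/2$. This pair contributes at least $1/4$.

At most $(2n+1)^6$ pairs $(b_1,b_2)$ have a given $n$, and $\sum_bG_{b,n}\le(2n+1)^3\,\mathbb EG$. Since $\sum_n(2n+1)^9e^{-n}$ converges, Eq. (30) follows.

## 7 Stability of the fully ferromagnetic phase

To first order in $a$, both polaron conditions of Ref. [5] read $\lambda(1+1/r)>1$. The scaling $r^{-2/5}$ is thus already contained in mean-field theory [7,8]. However, the smallness of $k_\downarrow a$ does not by itself justify this criterion. Textures on the scale $1/k_\uparrow$ enter Eq. (12) at the same order as uniform phases. The bounds derived above include them.

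For each labelled state we apply Eq. (22) at fixed $X$ and Eq. (24) at fixed $Y$. The terms $\int W$ and $J|I|$ cancel. Summing over labels and using Eqs. (28)–(30), we find for every state

$$\langle\Omega\rangle\ge-P|\Lambda|+\Big[cg-C\Big(\frac1{L^2}+\frac1{K^2}+\frac{L^3}K+\xi L^3+\ell L^2\Big)\Big]\langle\mathcal M\rangle.\tag{31}$$

If the bracket is positive, comparison with Eq. (7) proves saturation. It also gives $\langle\mathcal M\rangle=O(|\Lambda|^{2/3})$ in every ground state. If a box contains a point within distance $d$ of both species, its $t_b(1-t_b)$ is bounded below independently of $\Lambda$. Hence Eq. (6) follows as well.

**Above the threshold:** Let $\lambda>\lambda_*$, so that $g=c_\lambda/L$, with $\kappa$, $p_0$ and $J$ fixed by $\lambda$. We choose the remaining parameters in the following order.

1. Take $L$ so large that $L^{-2}$ is negligible compared with $g$.
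2. Take $K$ so large that $K^{-2}+L^3/K$ is negligible.
3. Take $\delta\le\delta_0(K,J)$ so small that the first part of $\xi L^3$ is negligible.
4. Take $r$ so large that $\ell=Kr^{-1/5}$ is as small as required in Sec. 5 and the remaining terms are negligible.

Rounding $L$ up to a multiple of $\ell$ does not affect these estimates. The bracket is then positive for every potential with $k_\downarrow R_0\le\delta K/2$.

**Below the threshold:** If $\lambda<\lambda_*$, some pair $(\gamma,u)$ has $\mathcal E_\lambda<0$. By continuity and linearity in the occupation numbers, we may take $\gamma$ to be a finite-rank projector with smooth, compactly supported orbitals. We may also take $u$ constant on the cubes of a grid. Let $\Lambda_0$ be a fixed cube, made of grid cubes, that contains the supports of $\rho$ and $1-u$.

Let $\Phi_\uparrow$ be the Slater determinant of $\gamma$. Let $\Phi_\downarrow$ fill each grid cube with a Dirichlet Fermi sea of density $un_\downarrow$. As $r\to\infty$, the heavy density divided by $n_\downarrow$ stays bounded and tends weakly to $u$. By Weyl's law, $\langle T_\downarrow-\epsilon_{F\downarrow}N_\downarrow\rangle$ tends to $\int W-P|\Lambda_0|$.

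We use the trial state $\Phi_\uparrow\Phi_\downarrow\prod_iF(x_i,Y)$ with $R=1/k_\downarrow>R_0$, so that $R\to0$ and $a/R\to0$. The number of light atoms is fixed, and Eqs. (9) and (10) give the following estimates.

- The norm is $1-O(R^2)$, and the cross term in the light kinetic energy is $O(R)$.
- The potential and the $x$-gradients of $F$ together contribute at most $\lambda\int u\rho+o(1)$.
- The $Y$-gradients of $F$ contribute $O(1/r)$. By the Schwarz inequality, their cross term is $O(r^{-1/2})$.

Thus $\langle\Omega\rangle\le-P|\Lambda_0|+\mathcal E_\lambda+o(1)$. Since $R_0\to0$, Eq. (8) holds for large $r$. This completes the proof of the statement for large mass ratio.

**Arbitrary mass ratio:** Hard spheres with $\lambda=6$ have $k_\downarrow R_0=9\pi r^{-2/5}$. The bracket in Eq. (31) is therefore positive for all $r$ above an absolute constant $r_0$. The bound persists for wider cores, which only restrict the admissible wavefunctions.

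For $r\le r_0$ we use Eq. (25). Since $\ell\le K$, we can choose a multiple $L$ of $\ell$ with $K^2\le L\le2K^2$. The bracket is then at least $L^3(c-C/K)$, which is positive for a large absolute $K$. Saturation therefore holds whenever $k_\uparrow a\ge8K^2$. Because $r^{2/5}k_\downarrow a=r^{3/5}k_\uparrow a$, the upper bound in Eq. (4) follows with $C_0=\max(9\pi,\,8K^2r_0^{3/5})$.

## 8 Conclusions

We proved that a repulsive Fermi mixture in three dimensions has a fully ferromagnetic phase. In this phase the equation of state (2) is exact, and the two species meet only in a volume of the order of a surface. For hard spheres the phase exists at every mass ratio, and the critical coupling is of order $r^{-2/5}$. At large mass ratio the threshold depends on the potential only through $a$. It lies within a factor of five of the polaron estimate, and coincides with it if the Lieb–Thirring conjecture holds.

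We have not determined $\lambda_*$ unconditionally, nor computed $C_0$, so the results do not replace numerical estimates for a particular mixture. They also concern purely repulsive potentials, which support no molecules. On the upper branch of a Feshbach resonance, the decay processes analyzed in Ref. [5] remain a separate constraint.
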